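\documentclass{amsart}
\usepackage{amssymb,amsmath}

\def\CC{\mathbb C}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\TT{\mathbb T}
\def\cK{\mathcal K}
\def\cM{\mathcal M}
\def\cP{\mathcal P}
\def\cS{\mathcal S}
\def\la{\lambda}
\def\al{\alpha}
\def\Re{\mathop{\rm Re}\nolimits}
\newcommand{\norm}[1]{\| #1 \|}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\renewcommand{\labelenumi}{(\alph{enumi})}
\allowdisplaybreaks

\begin{document}

\title[On M\"untz spaces]{Complementation and Classification of M\"untz
spaces with arbitrary exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Banach space spanned by the powers $x^{\la_n}$ for every
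increasing sequence with $\sum 1/\la_n<\infty$. In $L^p[0,1]$,
$1<p<\infty$, it is complemented and isomorphic to $\ell_p$. In each of
$C[0,1]$ and $L^1[0,1]$ exactly two isomorphism types occur, and the space
is complemented if and only if the exponents are quasi-lacunary. In
particular, every M\"untz space has a Schauder basis. The proofs use
expansions in dyadic families of rational functions.
As an application we decide when a diagonal system
can be steered by $L^q$ inputs that depend linearly and boundedly on the
target.
\end{abstract}
\keywords{M\"untz spaces, Projections, Schauder bases, Diagonal systems}
\maketitle

\section{Introduction}
Let $\Lambda=\{\la_1<\la_2<\dots\}$ be an infinite set of positive numbers
with
\begin{equation}\label{eq:muntz}
 \sum_{n=1}^\infty \frac1{\la_n}<\infty .
\end{equation}
No separation of the $\la_n$ is assumed. Put $X_p=L^p(0,\infty)$ for
$1\le p<\infty$, and let $X_\infty$ be the space of continuous functions on
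$[0,\infty)$ that vanish at infinity. A finite linear combination of the
functions $e^{-\la_nt}$ is a {\em M\"untz sum}, and the closure
$M_p=M_p(\Lambda)$ of these sums in $X_p$ is a {\em M\"untz space}. The
substitution $x=e^{-t}$ identifies $M_p$ isometrically with the closed span
of the powers $x^{\la_n-1/p}$ in $L^p[0,1]$ or $C[0,1]$. By the theorem of
M\"untz, (\ref{eq:muntz}) says precisely that $M_p\ne X_p$.

Three basic questions arise. Which Banach spaces occur as $M_p$? Which of
them are complemented in $X_p$? Does each have a basis? We refer to the
monograph of Gurariy and Lusky \cite{GL}, where these problems are studied
and remain open in general.

\begin{example}\label{ex:exponents}
\begin{enumerate}
\item The set $\Lambda$ is {\em quasi-lacunary} if the number of its points
in $[2^k,2^{k+1})$ is bounded in $k$. Then $M_p$ is isomorphic to $\ell_p$,
or to $c_0$ if $p=\infty$. This goes back to Gurariy and Matsaev \cite{GM}
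for lacunary sets; see \cite[Chapter 9]{GL}.
\item Newman \cite{Newman} and Al Alam \cite{AlAlam} constructed particular
sets for which $M_\infty$, respectively $M_1$, is not complemented.
\item The exponents $\la_n=n^2$, which belong to the heat equation, are not
quasi-lacunary. To our knowledge the isomorphism type of $M_p$, $p\ne2$,
has not been determined even for them.
\end{enumerate}
\end{example}

Under the gap condition $\inf(\la_{n+1}-\la_n)>0$, Ludkovsky and Lusky
\cite{LL} found a M\"untz space that contains complemented copies of all
the others. The existence of bases in $M_\infty$ under the same condition
is asserted in \cite{Lud}. We use neither result.

We answer the three questions for all $\Lambda$ and all $p$. If
$1<p<\infty$, then $M_p$ is complemented and isomorphic to $\ell_p$. If
$p\in\{1,\infty\}$ and $\Lambda$ is not quasi-lacunary, then $M_p$ is not
complemented, and it is isomorphic to the $\ell_1$-sum, respectively the
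$c_0$-sum, of the spaces of polynomials on the circle. A dichotomy of this
kind for weighted spaces of holomorphic functions is due to Lusky
\cite{Lusky}.

Our problem is related to the treatment of diagonal systems with scalar inputs
by Haak, Jacob, Partington and Pott \cite{HJPP}. They read controllability
as interpolation by Laplace transforms. To bound the input map, they expand
the input in a dyadic family of rational functions and sum two groups of
scales by different estimates. A projection onto $M_p$ is the adjoint of a
linear solution of the interpolation problem on $\Lambda$, and we construct
it from a Littlewood--Paley expansion, also in rational functions. The main point, needed for the
supremum norm, is that the poles of the rational functions are placed on
$\Lambda$ itself, by one rule at sparse scales and by another at crowded
ones.

Section~\ref{sec:2} introduces the model spaces and collects preliminary
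facts. Section~\ref{sec:3} contains the main results,
Theorems~\ref{thm:projection} and~\ref{thm:classification}.
Section~\ref{sec:examples} applies them to particular exponents and to the
control of diagonal systems.

\section{Complementation and Polynomial Spaces}\label{sec:2}
Scalars are complex; for real scalars see Remark~\ref{rem:real}. When
$p=\infty$, we read $\ell_p$ as $c_0$, also in direct sums, and $L^p(\TT)$
as $C(\TT)$. The standard facts on Banach spaces used below are in
\cite{Woj}.

\begin{definition}
We write $X\prec Y$ if the identity of $X$ factors through $Y$, that is, if
$X$ is isomorphic to a complemented subspace of $Y$. Let $\cP_n^p$ be the
span of $1,\zeta,\dots,\zeta^n$ in $L^p(\TT)$, and let $Z_p$ be the
$\ell_p$-sum of the spaces $\cP_n^p$, $n\ge1$.
\end{definition}

Let $F_n$ be the Fej\'er operator, with multiplier $(1-|j|/n)_+$, and put
$R_nh(\zeta)=\zeta^nh(1/\zeta)$. Both are contractions of $L^p(\TT)$, and
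\begin{equation}\label{eq:BP}
 F_n+R_nF_nR_n=I\qquad\text{on }\cP^p_n .
\end{equation}
The use of this identity goes back to Bourgain and Pe\l czy\'nski; see
\cite[III.E]{Woj}. The following properties are essentially known.

\begin{lemma}\label{lem:Z}
\begin{enumerate}
\item If $X$ is a countable $\ell_p$-sum of spaces $\cP_n^p$, $n\ge0$, with
repetitions allowed, then $X\prec Z_p$.
\item If $X\prec Z_p\prec X$, then $X\cong Z_p$.
\item If $1<p<\infty$, then $Z_p\cong\ell_p$. If $p\in\{1,\infty\}$, then
$Z_p\not\prec X_p$.
\item The space $Z_p$ has a basis.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For every $r\ge1$ the map $h(\zeta)\mapsto h(\zeta^r)$ takes $\cP_n^p$
isometrically onto a $1$-complemented subspace of $\cP^p_{rn+r-1}$.

(b) By (a) we have $X\prec\ell_p(Z_p)\prec X$. Pe\l czy\'nski's
decomposition method gives $X\cong\ell_p(Z_p)$, and this applies to $X=Z_p$
as well.

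(c) For $1<p<\infty$, the Marcinkiewicz--Zygmund inequalities show that
$\cP^p_n$ is uniformly isomorphic to $\ell_p^{n+1}$. The projection
constants of the spaces $\cP^\infty_n$ are unbounded. By Paley's inequality
$Z_1$ contains uniformly complemented copies of the spaces $\ell_2^n$,
which $L^1$ does not.

(d) Let $H$ be $H^1$ if $p=1$ and the disc algebra if $p=\infty$. It has a
basis \cite{Billard,Bochkarev}; let $E_n$ be the span of the first $n$
basis vectors. By (\ref{eq:BP}), the identity of $\cP_n^p$ factors through
$H\oplus H\cong H$, and hence through $E_m$ for all large $m$. Since
$F_m\to I$ strongly, the identity of $E_n$ factors through $\cP^p_m$ for
all large $m$. All these factorisations are uniformly bounded. By (b),
$Z_p$ is isomorphic to the $\ell_p$-sum of the $E_n$, which has a basis.
\end{proof}

For functions on $\RR$ we write $\widehat f(z)=\int e^{-zt}f(t)\,dt$. Given
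a function $a$ on $i\RR$, we denote by $a^\vee$ its inverse transform and
put $a(D)f=(a\widehat f\,)^\vee$. Let $H_\pm=L^2(\RR_\pm)$, and let $1_\pm$
be the corresponding orthogonal projections. If $a$ is bounded and
holomorphic in the right (left) half-plane, then $a(D)$ preserves $H_+$
(respectively $H_-$). The Blaschke product
\[
 B(z)=\prod_{\la\in\Lambda}\frac{\la-z}{\la+z}
 \quad\text{satisfies}\quad B(i\xi)=e^{-i\varphi(\xi)},\quad
 \varphi(\xi)=2\sum_{\la\in\Lambda}\arctan\frac\xi\la .
\]

\begin{lemma}\label{lem:model}
We have $H_+\ominus M_2=B(D)H_+$ and $H_-\oplus M_2=B(D)H_-$. Moreover,
$M_2\cap X_p\subseteq M_p$ for $1\le p\le\infty$.
\end{lemma}
\begin{proof}
A function $f\in H_+$ is orthogonal to $M_2$ exactly when $\widehat f$
vanishes on $\Lambda$. This gives the first identity, and the second
follows since $B(D)$ is unitary.

For a M\"untz sum $f$, the function $\widehat f/B$ therefore lies in $H^2$
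of the left half-plane. As $B$ is bounded on the line $\Re z=-\la_1/2$, we
get $\norm{e^{\la_1t/2}f}_2\le C_\Lambda\norm f_2$. Thus
$M_2\subseteq M_p$ for $p\le2$. For $p>2$, the averaging operators
$f\mapsto\varepsilon^{-1}\int_0^\varepsilon f(\cdot+s)\,ds$ map $M_2$ into
$M_p$ and converge strongly to the identity on $X_p$.
\end{proof}

We also need a theorem of Schwartz \cite[Chapter I]{Schwartz}: under
(\ref{eq:muntz}), every element of $M_p$ is real-analytic on $(0,\infty)$.
By the closed graph theorem, restriction from $M_p$ to $C^1[a,b]$ is then
bounded whenever $0<a<b<\infty$.

\section{Complemented and Isomorphic M\"untz Spaces}\label{sec:3}
Unless otherwise indicated, the constants in $\lesssim$, $\approx$ and
$O(\cdot)$ depend at most on $p$ and on the order of a derivative. For
$\xi>0$ put
\[
 T(\xi)=\frac1\xi+\sum_{\la\in\Lambda}\frac{2\la}{\la^2+\xi^2},\qquad
 N(\xi)=-\xi^2T'(\xi)
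       =1+\sum_{\la\in\Lambda}\frac{4\la\xi^3}{(\la^2+\xi^2)^2}.
\]
Then $T=\varphi'+1/\xi$ is a decreasing bijection of $(0,\infty)$. Looking
at each term, we see that $|N^{(r)}(\xi)|\lesssim\xi^{-r}N(\xi)$, that
$\xi N(\xi)$ increases and that $\xi^{-3}N(\xi)$ decreases. Also,
\begin{equation}\label{eq:term}
 \min\Bigl\{\frac\la\xi,\frac{\xi^3}{\la^3}\Bigr\}
 \le\frac{4\la\xi^3}{(\la^2+\xi^2)^2}
 \le4\min\Bigl\{\frac\la\xi,\frac{\xi^3}{\la^3}\Bigr\}.
\end{equation}
In particular, $N$ is bounded if and only if $\Lambda$ is quasi-lacunary.
For $k\in\ZZ$ let
\begin{gather*}
 t_k=T(2^k),\qquad N_k=N(2^k),\qquad d_k=2^{-k}N_k,\\
 I_k=(t_{k+1},t_k],\qquad w_k(t)=(1+|t-t_k|/d_k)^{-2}.
\end{gather*}
The intervals $I_k$ partition $(0,\infty)$, and
\begin{equation}\label{eq:doubling}
 \tfrac12N_k\le N_{k+1}\le8N_k,\qquad
 \tfrac38d_k\le|I_k|\le\tfrac32d_k,\qquad w_{k+1}\approx w_k .
\end{equation}

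\subsection{Complementation}
The orthogonal projection onto $M_2$ does not serve our purpose. When
exponents coalesce it tends to a Laguerre partial sum operator, and these
are uniformly bounded only for $4/3<p<4$ \cite{AW}. We construct other
projections and, in the manner of the equiconvergence theorems for
orthogonal expansions, compare them with a Dirichlet integral.

\begin{definition}
Let $\theta$ be a primitive of the inverse function $T^{-1}$. For
$t\in I_k$ put
\[
 \cK f(t)=\int_{I_{k-1}\cup I_k\cup I_{k+1}}
 \frac{\sin(\theta(t)-\theta(s))}{\pi(t-s)}\,f(s)\,ds .
\]
\end{definition}

The kernel of $\cK$ is real and symmetric. For $1<p<\infty$ the operator is
bounded on $L^p$, because the Hilbert transform is. Its kernel is $O(2^k)$
for $t\in I_k$, so for quasi-lacunary $\Lambda$ it is also bounded on $L^1$
and $L^\infty$.

A {\em $k$-symbol} is a function $a$ on $i\RR$ such that
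$\eta\mapsto a(i2^k\eta)$ is supported in $2^{-4}\le|\eta|\le2^4$ and is
$O(1)$ together with each of its derivatives. We fix real even $k$-symbols
$\chi_k$ and $\widetilde\chi_k$, the dyadic dilates of two functions, with
the following properties: $\chi_k$ is supported in
$2^{k-1}\le|z|\le2^{k+1}$, $\sum\chi_k=1$ off the origin, and
$\widetilde\chi_k=1$ for $2^{k-3}\le|z|\le2^{k+3}$.

\begin{lemma}\label{lem:phase}
Fix $k$ and write $x=(t-t_k)/d_k$. There is a real function
$\Theta=\Theta_k$ on $\RR$, with $-\Theta''\approx1$ and higher derivatives
$O(1)$, such that $N_k\Theta(x)-\theta(t)$ is constant on
$[t_{k+5},t_{k-5}]$ and the following holds for each $k$-symbol $a$.
\begin{enumerate}
\item If $a$ is supported in $i\RR_+$, then
$(Ba)^\vee(t)=2^kN_k^{-1/2}e^{iN_k\Theta(x)}\al(x)$, where
\[
 \al(x)=e^{i\pi/4}\Bigl(\frac{|\Theta''(x)|}{2\pi}\Bigr)^{1/2}
 \eta^{i}a(i2^k\eta)+O(N_k^{-1}),\qquad \eta=\Theta'(x),
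\]
in every seminorm of the Schwartz space $\cS(\RR)$.
\item $|(Ba)^\vee|\lesssim2^kN_k^{-1/2}w_k$.
\item If $a$ vanishes for $|z|<2^{k-1}$, then
$|(Ba)^\vee(t)|\lesssim2^kN_k^{-2}w_k(t)$ for $t\ge t_{k-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By complex conjugation we may suppose that $a$ is supported in $i\RR_+$.
Define $\Phi$ on $[2^{-5},2^5]$ by
$\varphi(2^k\eta)+\log\eta=2^kt_k\eta+N_k\Phi(\eta)$. Then
\[
 \Phi'(\eta)=\frac{T(2^k\eta)-t_k}{d_k},\qquad
 \Phi''(\eta)=-\frac{N(2^k\eta)}{N_k\eta^2}.
\]
Extend $\Phi$ to $\RR$ so that $-\Phi''\approx1$ and the higher derivatives
are $O(1)$. We have
\[
 (Ba)^\vee(t)=\frac{2^k}{2\pi}\int
 e^{iN_k(x\eta-\Phi(\eta))}\,\eta^ia(i2^k\eta)\,d\eta .
\]
Let $\Theta(x)$ be the critical value of $x\eta-\Phi(\eta)$, so that
$\Theta'=(\Phi')^{-1}$. For bounded $x$, (a) is the stationary phase
formula with a parameter \cite[Section 7.7]{Hormander}. For large $|x|$ it
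follows by repeated integration by parts. Part (b) follows from (a). In (c)
we have $x-\Phi'(\eta)\gtrsim1+|x|$ on the support, and we integrate by
parts twice.
\end{proof}

For $f\in\cS(\RR)$ we shall always write
\[
 g=B(D)^{-1}f,\qquad g_k=\widetilde\chi_k(D)g,\qquad
 S_kf=(B\chi_k)(D)\,1_-g_k .
\]
By Lemma~\ref{lem:phase}(b), $\norm{g_k}_\infty\lesssim
N_k^{1/2}\norm f_\infty$, and every $k$-symbol $a$ satisfies
\begin{equation}\label{eq:pairing}
 \Bigl|\int a(i\eta)\widehat g(i\eta)\,d\eta\Bigr|
 \lesssim\frac{N_k^{1/2}}{d_k}\int w_k|f|
 \lesssim N_k^{1/2}\norm f_\infty .
\end{equation}
Let $\cM$ be the Hardy--Littlewood maximal operator and $\mathcal H_*$ the
maximal truncated Hilbert transform.

\begin{lemma}\label{lem:sine}
There is a unimodular function $\epsilon_k$ such that
\[
 |S_kf|\lesssim\cM f+\mathcal H_*(\epsilon_kf)
 +\mathcal H_*(\overline{\epsilon_k}f).
\]
If $t\in I_J$ and $|J-k|\le2$, then
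$S_kf(t)=\chi_k(i\theta'(t))\,\cK f(t)+O(\norm f_\infty)$.
\end{lemma}
\begin{proof}
The kernel of $S_k$ is
\[
 S_k(t,s)=\int_0^\infty(B\chi_k)^\vee(t+r)\,
 \overline{(B\widetilde\chi_k)^\vee(s+r)}\,dr .
\]
Split each symbol into its parts on $i\RR_+$ and $i\RR_-$. The two mixed
terms add up to
\[
 \frac1{4\pi^2}\iint_{\xi\eta<0}e^{it\xi-is\eta}B(i\xi)\overline{B(i\eta)}\,
 \frac{\chi_k(i\xi)\widetilde\chi_k(i\eta)}{i(\eta-\xi)}\,d\xi\,d\eta .
\]
Lemma~\ref{lem:phase}(b), applied in each variable, shows that this is
$O(d_k^{-1}w_k(t)w_k(s))$. The other two terms are conjugate to each other.
With $y=(s-t_k)/d_k$, the first of them is
\[
 2^k\int_0^\infty e^{iN_k(\Theta(x+r)-\Theta(y+r))}
 \al(x+r)\overline{\widetilde\al(y+r)}\,dr ,
\]
where $\al,\widetilde\al$ are the amplitudes from
Lemma~\ref{lem:phase}(a). This is $O(2^k)$. The derivative of the phase is
$2^k(t-s)q(x+r,y+r)$, where $q$ is the divided difference of $\Theta'$.
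Here $-q\approx1$, and the derivatives of $q$ are $O(1)$. For
$|t-s|>2^{-k}$, two integrations by parts turn the term into
\[
 \frac{A(x,y)\,e^{iN_k(\Theta(x)-\Theta(y))}}{i(t-s)}
 +O\bigl(2^{-k}|t-s|^{-2}\bigr),\qquad
 A(x,y)=\frac{\al(x)\overline{\widetilde\al(y)}}{|q(x,y)|}.
\]
The function $A$ is Lipschitz and $O((1+|x-y|)^{-1})$. Writing
$\omega_\delta(t)=\delta^{-1}(1+|t|/\delta)^{-2}$, we conclude that
\[
 S_k(t,s)=2\Re\frac{A(x,x)e^{iN_k(\Theta(x)-\Theta(y))}}{i(t-s)}\,
 1_{\{2^{-k}<|t-s|\le d_k\}}
 +O\bigl((\omega_{2^{-k}}+\omega_{d_k})(t-s)\bigr).
\]
This proves the first claim. For the second,
$A(x,x)=\chi_k(i\theta'(t))/2\pi+O(1/N_k)$, and the error contributes
$O(N_k^{-1}\log N_k)$ to the $L^1(ds)$ norm. On the range of integration of
$\cK$ the phase equals $\theta(t)-\theta(s)$. That range extends a distance
$\approx d_k$ to either side of $t$, and the kernel of $\cK$ is $O(2^k)$.
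Changing the truncation therefore costs $O(1)$ in $L^1(ds)$.
\end{proof}

Let $\Omega_k=\{z:2^{k-2}<|z|<2^{k+2},\ |\arg z|<2\pi/3\}$. We shall meet
functions $F\in L^2(\RR)$ whose transforms have, for every $k$, the form
\begin{equation}\label{eq:form}
 \widehat F=B\cdot\bigl(\widehat{1_+g_k}+h_k\bigr)
\end{equation}
with $h_k$ meromorphic in $\Omega_k$. If this holds on
$\Omega_k\cap i\RR$, then
\begin{equation}\label{eq:pieces}
 \chi_k(D)F=\chi_k(D)f-S_kf+(B\chi_kh_k)^\vee .
\end{equation}
The sum $\sum w_k$ need not be bounded, so these pieces cannot simply be
added in the supremum norm. The next lemma uses holomorphy instead.

\begin{lemma}\label{lem:key}
Let $f\in\cS(\RR)$ with $\norm f_\infty\le1$, and let $F\in H_+$ satisfy
(\ref{eq:form}) for $z\in\Omega_k$, $\Re z>0$, and all $k$. Suppose that
$h_k=\sum_\nu h_k^\nu/b_\nu$, where each $b_\nu$ is a product of at most
two different factors of $B$, the $h_k^\nu$ are holomorphic in $\Omega_k$,
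and
\begin{equation}\label{eq:hyp}
 \sum_\nu\sup_{\Omega_k}|h_k^\nu|\lesssim2^{-k}N_k^{1/2}.
\end{equation}
Then $|F+\cK f|\lesssim1$ almost everywhere on $(0,\infty)$.
\end{lemma}
\begin{proof}
Let $t\in I_J$. We split the frequencies into three ranges. Near $i\RR$ we
have $|b_\nu|\approx1$, so $2^kN_k^{-1/2}\chi_kh_k$ is a $k$-symbol by
Cauchy's estimates. Sums of $\chi_k(D)f$ over intervals of indices are
$O(1)$.

{\em Middle frequencies.} By (\ref{eq:pieces}) and
Lemmas~\ref{lem:phase}(b) and~\ref{lem:sine},
\[
 \sum_{|k-J|\le2}\chi_k(D)F(t)=-\cK f(t)+O(1).
\]

{\em High frequencies.} For $k\ge J+3$ put $\delta_k=2^k(d_k+t-t_k)$. Then
$\delta_k\gtrsim\max\{N_k,2^{k-J}\}$, and Lemma~\ref{lem:phase}(c) gives
\[
 |(B\chi_kh_k)^\vee(t)|\lesssim\frac{N_k^{1/2}}{\delta_k^{2}},\qquad
 |S_kf(t)|\le\norm{g_k}_\infty\int_t^\infty|(B\chi_k)^\vee|
 \lesssim\frac{N_k^{1/2}}{\delta_k}.
\]
Both are $O(2^{-(k-J)/2})$. Hence the partial sums of the $L^2$-convergent
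series $\sum_{k\ge J+3}\chi_k(D)F$ are $O(1)$ on $I_J$.

{\em Low frequencies.} Let $z=x+iy$ with $x>0$. With
$u=2\la x/(\la^2+|z|^2)\le1$ we have
$|\la-z|^2/|\la+z|^2=(1-u)/(1+u)\le e^{-2u}$. Thus $|B|$ and $|B/b_\nu|$
are at most $e^{3-xT(|z|)}$. For $z\in\Omega_k$ it follows that
\[
 |\widehat F(z)|\lesssim N_k^{1/2}x^{-1}e^{-xT(|z|)} .
\]
Write $\sum_{k\le J-3}\chi_k(i\xi)=\chi(|\xi|)$, where $\chi(0)=1$, and put
$\chi^*(z)=\chi(|z|)-ixy\chi'(|z|)/|z|$. Then $\bar\partial\chi^*$ vanishes
on $i\RR$, so it is $O(2^{-2J}x)$. It is supported in
$2^{J-3}\le|z|\le2^{J-2}$, where $T(|z|)-t\ge cd_J$ with an absolute $c>0$.
Since $\widehat F\in H^2$, Stokes' formula yields
\begin{align*}
 \Bigl|\int\chi(|\xi|)e^{it\xi}\widehat F(i\xi)\,d\xi\Bigr|
 &\le2\iint_{x>0}|\bar\partial\chi^*(z)|\,e^{tx}|\widehat F(z)|\,dx\,dy\\
 &\lesssim2^{-J}N_J^{1/2}\int_0^\infty e^{-cd_Jx}\,dx\lesssim N_J^{-1/2}.
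 \qedhere
\end{align*}
\end{proof}

We now introduce the rational functions. With a large absolute integer
$\kappa$, put
\begin{gather*}
 \sigma(z)=\frac{z^\kappa}{(1-z)^{2\kappa}},\qquad
 \rho(z)=\Bigl(1-\Bigl(\frac z{z-1}\Bigr)^{2\kappa}\Bigr)^{2\kappa},\\
 \rho_l(z)=\rho(2^{-l}z)-\rho(2^{1-l}z).
\end{gather*}
Then $\rho^\vee\in L^1$, $\rho_l$ vanishes to order $2\kappa$ at $0$ and
$\infty$, and $\sum_{l\in\ZZ}\rho_l=1$ off $[0,\infty)$. Let $\cS_+$
consist of the restrictions of Schwartz functions to $[0,\infty)$.

\begin{theorem}\label{thm:projection}
For $1\le p\le\infty$ there is a linear map $P:\cS_+\to M_p$ that fixes
every M\"untz sum and satisfies
\begin{equation}\label{eq:main}
 \norm{Pf-\cK f}_p\le C_p\norm f_p ,
\end{equation}
where $C_p$ does not depend on $\Lambda$. In particular, $M_p$ is
complemented in $X_p$ if $1<p<\infty$, with a bound depending only on $p$,
and it is complemented for every $p$ if $\Lambda$ is quasi-lacunary.
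\end{theorem}
\begin{proof}
We shall factorise $\rho_l=u_lv_l$ into real rational functions bounded in
the left half-plane, and define, for $f\in\cS(\RR)$,
\[
 Eg=\sum_{l\in\ZZ}u_l(D)\,1_+\,v_l(D)g,\qquad F=B(D)Eg,\qquad
 Pf=(f-F)|_{[0,\infty)} .
\]
The series will converge in $L^2$. Clearly $Eg=0$ if $g\in H_-$, and
$g-Eg=\sum u_l(D)1_-v_l(D)g$ always lies in $H_-$. By
Lemma~\ref{lem:model}, $Pf$ depends only on the restriction of $f$ to
$[0,\infty)$, belongs to $M_2$, and equals $f$ for M\"untz sums. It remains
to prove (\ref{eq:main}) and $Pf\in X_p$. By Cauchy's formula for $1_+$,
(\ref{eq:form}) holds with
\begin{equation}\label{eq:h}
 h_k(z)=\frac1{2\pi}\int
 \frac{m(z,i\eta)-\widetilde\chi_k(i\eta)}{z-i\eta}\,
 \widehat g(i\eta)\,d\eta,\qquad m(z,\zeta)=\sum_lu_l(z)v_l(\zeta).
\end{equation}
The singularity at $z=i\eta$ is removable, since $m(z,z)=1$.

\smallskip
(a) {\em The case $p<\infty$.} Take $u_l(z)=\sigma(2^{-l}z)$. Then
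$\sum|u_l|^2$ and $\sum|v_l|^2$ are bounded on $i\RR$, so $E$ and $P$ are
bounded on $L^2$. Outside any fixed sector about $\RR_+$,
\[
 |m(z,\zeta)|\lesssim\min\{|z/\zeta|,|\zeta/z|\}^{\kappa-1}.
\]
Insert $1=\sum_j\chi_j(i\eta)$ in (\ref{eq:h}) and put
$f_j=\sum_{|r-j|\le4}\chi_r(D)f$. Cauchy's estimates and
(\ref{eq:pairing}) give
\begin{equation}\label{eq:h-standard}
 |h_k(z)|\lesssim2^{-k}\sum_j2^{-(\kappa-1)|k-j|}\,
 \frac{N_j^{1/2}}{d_j}\int w_j|f_j|
\end{equation}
for $z\in\Omega_k$ with $|\arg z|>\pi/3$. Now
$w_j(t)d_j^{-1}\int w_j|f_j|\lesssim\cM f_j(t)$. If $\kappa$ is large
enough, Lemma~\ref{lem:phase}(b) and (\ref{eq:doubling}) therefore imply
\[
 |(B\chi_kh_k)^\vee|\lesssim\sum_j2^{-|k-j|}\cM f_j .
\]
Substitute this in (\ref{eq:pieces}), and estimate $S_kf=S_kf_k$ by
Lemma~\ref{lem:sine}. For $1<p<\infty$, the Littlewood--Paley inequalities
and the boundedness of $\cM$ and $\mathcal H_*$ on $L^p(\ell_2)$ (see
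\cite{Grafakos}) give $\norm F_p\lesssim\norm f_p$. This proves
(\ref{eq:main}) for these $p$.

For $p=1$ we use the adjoint $E^*=\sum v_l(-D)1_+u_l(-D)$. It has the same
form as $E$, with the poles reflected to the negative axis. Hence
$B(D)E^*g\in H_+$, and the corresponding functions $h_k$ are holomorphic
and satisfy (\ref{eq:h-standard}) on all of $\Omega_k$. Lemma~\ref{lem:key}
applies with a single term and $b_\nu=1$. It gives
$\norm{P^*f-\cK f}_\infty\lesssim\norm f_\infty$ for
$f\in C_c^\infty(0,\infty)$. Since $\cK$ is symmetric, (\ref{eq:main})
follows by duality. Also $Pf\in M_2\subseteq M_1$.

\smallskip
(b) {\em The case $p=\infty$: choice of the poles.} Call $l$ {\em sparse}
if $N_l\le30$, and {\em crowded} otherwise. Let $\la(l)$ be the largest
element of $\Lambda$ not exceeding $2^l$, or $\la_1$ if there is none. For
sparse $l$ put
\[
 u_l(z)=\frac1{\la(l)-z}.
\]

Let $\Lambda^*$ consist of those points of $\Lambda$ that share their
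interval $[2^j,2^{j+1})$ with another point of $\Lambda$. By
(\ref{eq:term}), $\Lambda\setminus\Lambda^*$ contributes at most $13$ to
$N_l$. So if $l$ is crowded, one of the sets $\Lambda^*\cap[2^l,\infty)$
and $\Lambda^*\cap(0,2^l)$ contributes at least $N_l/4$. Let $\mu$ be the
point of this set nearest to $2^l$, let $\mu\in[2^j,2^{j+1})$, and let
$\mu'\ne\mu$ be a point of $\Lambda$ in the same interval. Put
\[
 u_l(z)=\frac z{(\mu-z)(\mu'-z)} .
\]
By (\ref{eq:term}) and the choice of $\mu$,
\begin{equation}\label{eq:growth}
 N_k\gtrsim8^{k-l}N_l\quad\text{if }l\le k\le j,\qquad
 N_k\gtrsim2^{l-k}N_l\quad\text{if }j\le k\le l .
\end{equation}

The crowded indices are bounded below. If $\mu\ge2^l$, then
$1\le4\sum_{\la\ge\mu}(2^l/\la)^3$, so $\mu\le C_\Lambda2^{3l/2}$ by
(\ref{eq:muntz}). Moreover $(1+|z|)|u_l(z)|\le C_\Lambda$ on $i\RR$, and
$|\widehat g|=|\widehat f|$ decreases rapidly. The $l$-th term of $Eg$ thus
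has norm at most $C_{\Lambda,f}2^{-|l|/2}$ in $W^{1,2}(\RR)$. Consequently
$Pf\in X_\infty$. Since each $Bu_l$ is bounded in the right half-plane, we
also have $F\in H_+$.

A function in $\cS_+$ has a Schwartz extension with at most twice its
supremum norm. By Lemma~\ref{lem:key}, it now suffices to verify
(\ref{eq:hyp}) when $\norm f_\infty\le1$.

\smallskip
(c) {\em A single scale.} Let $u$ be one of the functions $1$, $1/z$,
$u_l$, and put
\[
 h_{k,l}[u](z)=\frac1{2\pi}\int
 \frac{u(z)/u(i\eta)-\widetilde\chi_k(i\eta)}{z-i\eta}\,
 \rho_l(i\eta)\widehat g(i\eta)\,d\eta ,
\]
so that $h_k=\sum_lh_{k,l}[u_l]$. Let $b$ be the product of the Blaschke
factors at the positive poles of $u$. Then $|b|\lesssim1$ and
$|bu|\approx|u(i2^k)|$ on $\Omega_k$. We claim that
\begin{equation}\label{eq:single}
 |b\,h_{k,l}[u]|\lesssim
 N_l^{1/2}\,\frac{|u(i2^k)|}{|u(i2^l)|}\,2^{-\max\{k,l\}}
 \qquad\text{on }\Omega_k .
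\end{equation}
Indeed, the product of $b(z)\chi_r(i\eta)$ with the factor in front of
$\widehat g$ is an $r$-symbol times
\[
 2^{-2\kappa|r-l|}\,\frac{|u(i2^k)|}{|u(i2^r)|}\,2^{-\max\{k,r\}}.
\]
For $|r-k|\ge6$ this is immediate. For $|r-k|\le5$, split the numerator
into $u(z)/u(i\eta)-1$ and $1-\widetilde\chi_k(i\eta)$. The first part
gives a holomorphic divided difference, and on the support of the second we
have $|z-i\eta|\gtrsim2^k$. Now (\ref{eq:pairing}), (\ref{eq:doubling}) and
summation over $r$ prove (\ref{eq:single}).

\smallskip
(d) {\em The crowded scales.} For crowded $l$ and $u=u_l$, the right-hand
side of (\ref{eq:single}) is comparable to
$2^{-k}N_k^{1/2}\varepsilon_{k,l}$, where
\[
 \varepsilon_{k,l}=(N_l/N_k)^{1/2}\,2^{|l-j|-|k-j|}\min\{1,2^{k-l}\}.
\]
Suppose that, in moving from $l$ to $k$, we make $r$ steps towards $j$ and
then $s$ steps away from it. By (\ref{eq:growth}) and (\ref{eq:doubling}),
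\[
 \varepsilon_{k,l}\lesssim
 \begin{cases}(8^{-r}2^s)^{1/2}\,2^{r-s},&k\ge l,\\
 (2^{-r}8^s)^{1/2}\,2^{r-s}\,2^{-r-s},&k<l.\end{cases}
\]
Both expressions equal $2^{-|k-l|/2}$, which is summable over $l$.

\smallskip
(e) {\em The sparse scales.} Let $a_l=(\rho_l(D)g)(0)$. For sparse $l$ we
have $a_l=O(1)$ by (\ref{eq:pairing}), and
\[
 h_{k,l}[u_l]=h_{k,l}[1]+\frac{a_l}{\la(l)-z}
 =h_{k,l}[1/z]+\frac{a_l\,\la(l)}{z(\la(l)-z)} .
\]
Use the first expression for $l>k$ and the second for $l\le k$. By
(\ref{eq:single}), the terms $h_{k,l}[1]$ and $h_{k,l}[1/z]$ that occur are
$O(2^{-k-|k-l|})$. The rational terms are to be grouped by the value of
$\la(l)$, using the following cancellation.

{\em Let $\mu<\mu'$ be consecutive points of $\Lambda\cup\{0\}$, let
$G\subseteq[\mu,\mu')$ be an interval, and let $L$ be the set of sparse $l$
with $2^l\in G$. Then $\sum_{l\in L}a_l=O(1)$.}

To see this, put
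$e(\xi)=\xi^{-1}\sum_{\la\le\mu}\la+\xi^3\sum_{\la\ge\mu'}\la^{-3}$. By
(\ref{eq:term}), $e\le N-1\le4e$ on $G$. The indices with $2^l\in G$ and
$e(2^l)\le1$ form an interval $L'\subseteq L$. The set $L\setminus L'$ has
$O(1)$ elements, and $\sum_{L'}e(2^l)=O(1)$. With
$\tau=2\sum_{\la\ge\mu'}1/\la$ we have
$1/B(i\xi)=\pm e^{i\tau\xi+i\psi(\xi)}$, with a constant sign, where
\[
 \psi(\xi)=-2\sum_{\la\le\mu}\arctan\frac\la\xi
 +2\sum_{\la\ge\mu'}\Bigl(\arctan\frac\xi\la-\frac\xi\la\Bigr).
\]
Termwise, $|\psi(\xi)|+|\xi\psi'(\xi)|\lesssim e(|\xi|)$ for all $\xi\ne0$.
Apply the inequality
$\norm{v^\vee}_1\lesssim\norm v_2^{1/2}\norm{v'}_2^{1/2}$ to
$v=\rho_l\cdot(e^{i\psi}-1)$. It gives
\[
 a_l=\pm(\rho_l(D)f)(\tau)+O(e(2^l)).
\]
The sum of the main terms over $L'$ telescopes and is at most
$2\norm{\rho^\vee}_1$ in modulus. This proves the cancellation.

After multiplication by the Blaschke factor at $\mu$, the group with
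$\la(l)=\mu$ and $l>k$ is therefore $O(1/(\mu+2^k))$ on $\Omega_k$. It
occurs only if $\mu=\la(k)$ or $\mu>2^k$. The group with $l\le k$ is
$O(2^{-k}\mu/(\mu+2^k))$, and it occurs only if $\mu=\la(k)$ or
$\mu\le2^k$. Each dyadic interval contains $O(1)$ of the values $\la(l)$,
so these bounds add up to $O(2^{-k})$. This establishes (\ref{eq:hyp}), and
with it (\ref{eq:main}).

The last assertion of the theorem follows from the boundedness of $\cK$ and
the density of $\cS_+$.
\end{proof}

\subsection{Classification}
In the variable $\theta$, the operator $\cK$ is locally a Fourier partial
sum. This leads to one half of the classification.

\begin{proposition}\label{prop:upper}
For $1\le p\le\infty$ we have $M_p\prec Z_p$. If $\Lambda$ is
quasi-lacunary, then $M_p\prec\ell_p$.
\end{proposition}
\begin{proof}
Choose smooth real functions $\gamma_k$, supported in $I_k\cup I_{k+1}$,
with $\sum\gamma_k^2=1$ on $(0,\infty)$ and $|\gamma_k'|\lesssim1/d_k$. Let
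$I_k^*=I_{k-1}\cup\dots\cup I_{k+2}$. Choose an integer $m_k\approx N_k$
such that $y_k=\theta/m_k$ maps $I_k^*$ onto an interval of length at most
$1$, which we regard as an arc of $\TT=\RR/2\pi\ZZ$. On $I_k^*$ we have
$y_k'\approx d_k^{-1}$ and $|y_k''|\lesssim d_k^{-2}$. Define
\[
 U_kf=d_k^{1/p}(\gamma_kf)\circ y_k^{-1},\qquad
 V_kh=d_k^{-1/p}\gamma_k\cdot(h\circ y_k),
\]
both extended by zero. Let $\Sigma_m$ be the Fourier projection onto the
frequencies $|j|\le m$, and let $D_m$ be its kernel. Then
$D_m(y)=\sin(my)/\pi y+O(1)$ for $|y|\le\pi$, and so
\[
 \frac{\sin(\theta(t)-\theta(s))}{\pi(t-s)}
 =D_{m_k}\bigl(y_k(t)-y_k(s)\bigr)y_k'(s)+O(1/d_k),\qquad s,t\in I_k^* .
\]
The commutator of $\Sigma_{m_k}$ with the Lipschitz function
$\gamma_k\circ y_k^{-1}$ has kernel $O(1)$. Hence
\begin{equation}\label{eq:transplant}
\begin{split}
 \norm{\Sigma_{m_k}U_kf-U_k\cK f}_p&\lesssim\norm f_{L^p(I_k^*)},\\
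 \norm{\cK V_kh-V_k\Sigma_{m_k}h}_p&\lesssim\norm h_p .
\end{split}
\end{equation}
Note also that $\cK V_kh$ vanishes outside $I_k^*$.

Let $Y_k$ be $L^p(\TT)$ with the norm $\norm h_p+\norm{\Sigma_{m_k}h}_p$,
and let $Y$ be the $\ell_p$-sum of the $Y_k$. Put $M=M_p$ if $p<\infty$,
and $M=\{f\in M_\infty:f(0)=0\}$ otherwise. By Lemma~\ref{lem:Z}(a) it
suffices to treat $M$.

For a M\"untz sum $f\in M$, (\ref{eq:main}) gives
$\norm{\cK f}_p\lesssim\norm f_p$. If $p=\infty$, then moreover
$U_kf\to0$ in $C^1(\TT)$ as $|k|\to\infty$, so $\norm{U_kf}_{Y_k}\to0$. By
(\ref{eq:transplant}), $Uf=(U_kf)$ thus extends to a bounded operator
$M\to Y$. Likewise, (\ref{eq:main}) and (\ref{eq:transplant}) show that
$V(h_k)=P\sum V_kh_k$, defined on finitely supported sequences of smooth
functions, extends to a bounded operator $Y\to M_p$.

For a M\"untz sum $f\in M$, the remainder $r_n=\sum_{|k|>n}V_kU_kf$ lies in
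$\cS_+$, and $\norm{r_n}_p+\norm{\cK r_n}_p\to0$ by (\ref{eq:transplant}).
Therefore $VUf=\lim P(f-r_n)=f$. Composing $V$ with a projection onto $M$,
we obtain $M\prec Y$.

It remains to pass to finite dimensions. Let $W_r$ be the de la
Vall\'ee Poussin operator, whose multiplier is $1$ for $|j|\le r$, is $0$
for $|j|\ge2r$, and is linear in between. Its norm is at most $3$. By the
theorem of Schwartz, each $U_k:M\to Y_k$ is compact. We can thus choose
$r_k\ge m_k$ with $\sum\norm{(I-W_{r_k})U_k}<1/\norm V$, and then
$V(\bigoplus W_{r_k})U$ is invertible on $M$. Writing $m=m_k$ and $r=r_k$,
split
\[
 W_r=\Sigma_m+(W_m-\Sigma_m)+(W_r-W_m)W_{2r}\qquad\text{on }Y_k .
\]
The first term factors through $\cP_{2m}^p$. The second has its spectrum in
$m<|j|<2m$. Its two halves are separated by the translates of the
multiplier of $W_m$ by $\pm2m$, so it factors through
$\cP_m^p\oplus\cP_m^p$. In the third term, $W_r-W_m$ has norm at most $6$
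from $L^p(\TT)$ to $Y_k$, and the finite rank operator $W_{2r}$ on
$L^p(\TT)$ factors through some $\ell_p^n$. All these factorisations are
bounded uniformly in $k$, and Lemma~\ref{lem:Z}(a) gives $M\prec Z_p$. If
$\Lambda$ is quasi-lacunary, the $m_k$ are bounded, and we get
$M\prec\ell_p$.
\end{proof}

For the converse we show that, at a very crowded scale, oscillations a
little slower than $e^{i\theta}$ almost belong to $M_p$, while those a
little faster almost annihilate it.

\begin{proposition}\label{prop:lower}
If $p\in\{1,\infty\}$ and $\Lambda$ is not quasi-lacunary, then
$Z_p\prec M_p$.
\end{proposition}
\begin{proof}
Fix a real $\gamma\in C_c^\infty(-1/4,0)$ with $\int\gamma^2=1$. For real
$\beta$ with $|\beta|\ge1$ put
\[
 e_{k,\beta}(t)=\gamma(x)e^{i\beta x}e^{i\theta(t)},\qquad x=(t-t_k)/d_k .
\]
This function is supported in $I_k$. Let $\pm$ be the sign of $\beta$. We
claim that there is
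$\widetilde e_{k,\beta}\in B(D)H_\pm\cap L^1\cap C_0(\RR)$ with
\begin{equation}\label{eq:almost}
 d_k^{-1/q}\norm{e_{k,\beta}-\widetilde e_{k,\beta}}_q
 \le\frac C{|\beta|}+\frac{C_\beta}{N_k},\qquad q\in\{1,\infty\}.
\end{equation}
By Lemma~\ref{lem:phase}(a) we can choose
$a(i2^k\eta)=a_0(\eta)e^{i\beta\Phi'(\eta)}$, with $a_0$ supported in
$[1,2]$ and all its derivatives $O(1)$, so that
\[
 \bigl|2^{-k}N_k^{1/2}(Ba)^\vee-e_{k,\beta}\bigr|\le C_\beta N_k^{-1}w_k .
\]
Put $\sigma_\pm(z)=\sigma(\mp2^{-k}z)$ and $v=(a/\sigma_\pm)^\vee$. The
phase in the integral for $v(s)$ has derivative $2^ks+\beta\Phi''(\eta)$,
and for $s\in\RR_\mp$ its two terms have the same sign. Two integrations by
parts give $|v(s)|\lesssim2^k(|\beta|+2^k|s|)^{-2}$ there, whence
$\norm{1_\mp v}_1\lesssim1/|\beta|$. Summing Lemma~\ref{lem:phase}(b) over
the dyadic pieces of $\sigma_\pm$, we get
$\norm{(B\sigma_\pm)^\vee}_q\lesssim2^kN_k^{-1/2}d_k^{1/q}$. Since
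$\sigma_\pm(D)$ preserves $H_\pm$, the claim holds with
\[
 \widetilde e_{k,\beta}=2^{-k}N_k^{1/2}\,(B\sigma_\pm)^\vee*(1_\pm v).
\]
By Lemma~\ref{lem:model}, the restriction of $\widetilde e_{k,\beta}$ to
$[0,\infty)$ belongs to $M_p$ if $\beta<0$, and annihilates $M_p$ if
$\beta>0$.

Given $n\ge1$ and $L\ge2$, let $\beta_j=-(j+\frac12)L$. For $h\in\cP_n^p$
with coefficients $h_j$, and for $f\in L^p(0,\infty)$, define
\[
 Jh=d_k^{-1/p}\sum_{j=0}^nh_j\,e_{k,\beta_j},\qquad
 Qf=d_k^{1/p-1}\sum_{|j|\le n}\Bigl(1-\frac{|j|}n\Bigr)
 \langle f,e_{k,\beta_j}\rangle\,\zeta^j .
\]
As $|Jh|=d_k^{-1/p}|\gamma(x)h(e^{-iLx})|$, we have $\norm J\lesssim1$. The
kernel of $Q$ has modulus $d_k^{1/p-1}|\gamma(x)|$ times the Fej\'er kernel
at $\zeta e^{iLx}$. Hence $\norm{Qf}_p\lesssim\norm f_{L^p(I_k)}$.

Define $\widetilde J:\cP_n^p\to M_p$ by replacing $e$ with $\widetilde e$
in $J$. Define $\widetilde Q:M_p\to\cP_n^p$ by omitting the terms with
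$j<0$ from $Q$. The $N_k$ are unbounded as $k\to+\infty$. Choosing first
$L$ and then $k$, we can make the four numbers
\[
 \norm{\widetilde J-J},\qquad\norm{\widetilde Q-Q|_{M_p}},\qquad
 \norm{QJ-F_n|_{\cP_n^p}},\qquad\norm{Q1}_p
\]
as small as we please. For the first two this follows from
(\ref{eq:almost}). For the third, use
$d_k^{-1}\langle e_{k,\beta_j},e_{k,\beta_{j'}}\rangle=\delta_{jj'}+O(1/L)$.
For the fourth, integration by parts gives
$|\langle1,e_{k,\beta}\rangle|\le C_\beta d_k/N_k$.

Carry this out twice for each $n$, with pairwise different indices $k>0$
and with errors of total sum less than $\delta$. Call the resulting
operators $\widetilde J_n,\widetilde Q_n$ and
$\widetilde J_n',\widetilde Q_n'$, and put
\[
 \mathbf J(h^{(n)})=\sum_n\bigl(\widetilde J_nh^{(n)}
 +\widetilde J_n'R_nh^{(n)}\bigr),\qquad
 \mathbf Qf=\bigl(\widetilde Q_nf+R_n\widetilde Q_n'f\bigr)_n .
\]
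The intervals $I_k$ are disjoint, so $\mathbf J:Z_p\to M_p$ and
$\mathbf Q:M_p\to Z_p$ have norm $O(1)$. When $p=\infty$, the sequence
$\mathbf Qf$ does tend to zero, because $f$ is continuous at $0$ and
$Q_n1,Q_n'1\to0$. By (\ref{eq:BP}),
$\norm{\mathbf Q\mathbf J-I}=O(\delta)$. Thus $\mathbf Q\mathbf J$ is
invertible for small $\delta$.
\end{proof}

\begin{theorem}\label{thm:classification}
Let $\Lambda$ satisfy (\ref{eq:muntz}).
\begin{enumerate}
\item If $1<p<\infty$, then $M_p$ is complemented in $L^p$ and isomorphic
to $\ell_p$.
\item If $\Lambda$ is quasi-lacunary, then $M_1\cong\ell_1$ and
$M_\infty\cong c_0$, and both are complemented.
\item If $\Lambda$ is not quasi-lacunary, then $M_1\cong Z_1$ and
$M_\infty\cong Z_\infty$. Neither is isomorphic to a complemented subspace
of its ambient space.
\end{enumerate}
In all cases $M_p$ has a Schauder basis.
\end{theorem}
\begin{proof}
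Complementation comes from Theorem~\ref{thm:projection}. By Pe\l czy\'nski's
theorem, an infinite-dimensional complemented subspace of $\ell_p$ or $c_0$
is isomorphic to the whole space. So Proposition~\ref{prop:upper} and
Lemma~\ref{lem:Z}(c) give (a), and recover the known isomorphisms in (b).
Part (c) follows from Propositions~\ref{prop:upper} and~\ref{prop:lower}
with Lemma~\ref{lem:Z}(b),(c). The last assertion follows from
Lemma~\ref{lem:Z}(d).
\end{proof}

\begin{remark}\label{rem:real}
\begin{enumerate}
\item In $C[0,1]$ one often includes the constant function. This adds one
dimension and changes none of the conclusions.
\item The theorem holds for real M\"untz spaces, with $Z_p$ regarded as a
real space. Indeed, taking real parts projects $M_p$ onto the real M\"untz
space. In Proposition~\ref{prop:lower} replace $\widetilde J$ by
$2\Re\widetilde J$. The additional error is small, since
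$|\langle\overline{e_{k,\beta}},e_{k,\beta'}\rangle|\le
C_{\beta,\beta'}d_k/N_k$ by integration by parts.
\end{enumerate}
\end{remark}

\section{Examples}\label{sec:examples}
{\bf Particular exponents.} The sequences $(n^s)$ with $s>1$ and
$(e^{\sqrt n})$ are not quasi-lacunary. Nor is the union of the blocks of
integers $\{2^n+1,\dots,2^n+n\}$. The corresponding powers therefore span
mutually isomorphic, uncomplemented subspaces of $C[0,1]$, each with a
basis. By Proposition~\ref{prop:upper}, the span of the powers $x^{n^2}$
contains a complemented copy of every M\"untz space with the same $p$. This
identifies the maximal space of \cite{LL} as $Z_p$.

\smallskip

{\bf Diagonal systems.} Consider the system
\[
 x_n'(t)=-\la_nx_n(t)+c_nu(t),\qquad n\ge1,
\]
with a scalar input $u$ and all $c_n\ne0$. This is the memoryless case of
\cite{HJPP}. Its infinite-time input map is
$\mathcal B_\infty u=(c_n\widehat u(\la_n))_n$. For $1<q\le\infty$ let
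$\mathcal R_q=\mathcal B_\infty L^q(0,\infty)$ be the reachable space,
normed by the least cost of an input. If $p$ is the conjugate index, the
kernel of $\mathcal B_\infty$ is the annihilator of $M_p$. So
$\mathcal R_q$ is isometric to $M_p^*$. If $P$ is a bounded projection onto
$M_p$, then $\mathcal B_\infty u\mapsto P^*u$ is a well-defined bounded
right inverse of $\mathcal B_\infty$; here $P^*$ is the Banach space
adjoint.

For $1<q<\infty$ it follows that $\mathcal R_q\cong\ell_q$. Moreover, every
reachable state is attained by an input that depends linearly on the state
and is optimal up to a factor depending only on $q$.

For $q=\infty$, a bounded linear right inverse exists if and only if
$\Lambda$ is quasi-lacunary. Indeed, in the other case
$\mathcal R_\infty\cong Z_1^*$ contains uniformly complemented copies of
the spaces $\ell_2^n$, which $L^\infty$ does not.

\smallskip

{\bf Heat conduction.} For a rod of length one with Dirichlet control at
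one end we have $\la_n=\pi^2n^2$. The states of a rod that are reachable
with $L^2$ inputs were described by Hartmann and Orsoni \cite{HO} in terms
of a Bergman space. By the above, for every $1<q<\infty$ the rod can be
steered, in infinite time, by nearly optimal $L^q$ inputs that are linear
in the target. For bounded inputs no bounded linear choice exists.

\end{document}
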